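\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\calF{\mathcal{F}}
\newcommand\calX{\mathcal{X}}
\newcommand\frA{\mathfrak{A}}
\newcommand\e{\varepsilon}
\newcommand\one{\mathbf{1}}
\newcommand\sfx{\mathsf{x}}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\begin{center}
{\LARGE Moving boxes, multiscale flatness, and the distortion of nilpotent
groups in commutative and noncommutative $L^1$\\[5mm]}
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
We study embeddings of finitely generated groups of polynomial growth into
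$L^1$ spaces. Unless the group is virtually abelian, its ball of radius $R$
requires distortion at least $c(\log R)^{1/4}$ in $L^1$, and no larger exponent
is valid for all such groups. The same ball requires distortion at least
$(\log R)^{1/12-o(1)}$ in the trace class, and in the predual of any von Neumann
algebra. The known arguments for the Heisenberg group rest on the geometry of
cuts, which is poorly understood in higher step and is not available for
noncommutative targets. We work directly with the horizontal gradient, and use
that its averages can turn appreciably only on a small fraction of the scales.
\end{minipage}
\end{center}

\section{Introduction}
\subsection{The result}

Let $\Gamma$ be a finitely generated group of polynomial growth, $d_\Gamma$ a
word metric, and $B_R^\Gamma$ the ball of radius $R$ around the identity. For a
Banach space $\calX$ we denote by $c_\calX(\Gamma,R)$ the infimum of all $D$ for
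which there is a map $h:B_R^\Gamma\to\calX$ with
\begin{equation}\label{eqdist}
\frac1D\, d_\Gamma(\gamma,\gamma')\le\|h(\gamma)-h(\gamma')\|\le
d_\Gamma(\gamma,\gamma')\qquad\text{for all }\gamma,\gamma'\in B_R^\Gamma\,.
\end{equation}
The question is how fast this quantity grows if $\Gamma$ is not virtually
abelian.

For uniformly convex targets the answer is known. The Heisenberg group was
treated by Austin, Naor and Tessera \cite{ANT} and by Lafforgue and Naor
\cite{LN}, and general groups by Ryoo \cite{Ryoo}. For $\calX=L^p$ with
$1<p<\infty$ the order of growth is $(\log R)^{1/\max\{p,2\}}$. These proofs use
that bounded martingales in $\calX$ have small increments on most scales, which
is false for $p=1$.

The case $p=1$ has received particular attention because of its link with the
sparsest cut problem \cite{LeeNaor}. Cheeger and Kleiner \cite{CK} proved that
the Heisenberg group does not embed into $L^1$, by writing a Lipschitz map as a
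superposition of sets of finite perimeter. Cheeger, Kleiner and Naor \cite{CKN}
obtained a rate $(\log R)^c$. Naor and Young then determined the exact order,
which is $(\log R)^{1/2}$ for the Heisenberg groups of dimension at least five
\cite{NY1} and $(\log R)^{1/4}$ in dimension three \cite{NY2}. The quantitative
results rely on a detailed description of surfaces in these specific groups.

Much less is known beyond this setting. Every nonabelian simply connected
nilpotent Lie group has a nonabelian quotient of step two, but embeddings do not
pass to quotients, and the group need not contain an undistorted Heisenberg
subgroup. The Engel group is the simplest example. Eriksson-Bique, Gartland,
Le Donne, Naples and Nicolussi Golo \cite{EGLNN} proved by iterated blow-ups that
none of these groups embeds quasi-isometrically into $L^1$. Their argument gives
no rate, and we are not aware of any rate valid for all groups.

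A second difficulty appears if $L^1$ is replaced by the trace class $S_1$, or by
another noncommutative $L^1$ space, since maps into these spaces are not
superpositions of cuts. The Radon--Nikod\'ym property of $S_1$ excludes an
embedding of the continuous Heisenberg group, but it gives no uniform information
on finite subsets. To our knowledge it has remained open whether
$c_{S_1}(\Gamma,R)$ is unbounded, even if $\Gamma$ is the Heisenberg group.

We answer both questions.

\begin{theorem}\label{theo1}
Let $\Gamma$ be a finitely generated group of polynomial growth which is not
virtually abelian. There is $c>0$, depending only on $\Gamma$ and $d_\Gamma$,
such that the following holds for all $R\ge16$.
\begin{enumerate}
\item[(i)] If $\calX=L^1(\mu)$ for some measure $\mu$, then
\begin{equation*}
c_\calX(\Gamma,R)\ge c\,(\log R)^{1/4}\,.
\end{equation*}
\item[(ii)] If $\calX$ is the dual of a unital $C^*$-algebra, then
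\begin{equation*}
c_\calX(\Gamma,R)\ge c\,\frac{(\log R)^{1/12}}{(\log\log R)^{1/4}}\,.
\end{equation*}
\end{enumerate}
\end{theorem}

The predual of a von Neumann algebra is a subspace of its dual, so (ii) covers
$S_1$ and all other noncommutative $L^1$ spaces. The exponent in (i) is the best
one that holds for all $\Gamma$. We do not claim that the exponent in (ii) is
optimal (see Section~\ref{secupper}).

Our starting point is an idea that Conti, Garroni and M\"uller \cite{CGM}
introduced for a phase field model of dislocations. They split a singular kernel
into dyadic pieces, and observed that the total variation lost in successive
mollifications forms a telescoping sum. Hence little is lost on most scales, and
there the averaged gradient points locally in one direction
\cite[Lemma~6.2 and Section~8]{CGM}. We apply this to the horizontal gradient on a
nilpotent group. If it points in one direction, then the function is almost
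constant along a family of horizontal lines, and this makes commutators cheap.
A pigeonhole argument over scales is also central in \cite{CKN}, where it is
applied to the intersections of a set with lines and is followed by a stability
theorem for monotone sets. We need no classification of sets.

Two further ingredients are required. To reach the exponent $1/4$, the averages
must be taken over long thin boxes which are aligned with the gradient, and we
let these boxes turn slowly as the scale decreases. For noncommutative targets a
gradient has no pointwise direction. We replace the total variation by a norm
whose flatness splits the map into finitely many pieces, each with a direction of
its own.

\subsection{Connection with the vertical perimeter}\label{secvertical}

Fix $s\ge2$. Let $G$ be the simply connected Lie group whose Lie algebra is free
nilpotent of step $s$ on two generators $X_1,X_2$, which we view as
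left-invariant vector fields. We write $dx$ for the Haar measure, $d$ for the
Carnot--Carath\'eodory distance in which $X_1,X_2$ are orthonormal, and
$|x|=d(e,x)$. We set
\begin{equation*}
g_t=\exp\bigl(t^2[X_1,X_2]\bigr)\,,\qquad t>0\,,
\end{equation*}
so that $|g_t|=t|g_1|$. Theorem~\ref{theo2} below, applied to left convolutions of
a characteristic function and combined with Fatou's lemma, shows that every
bounded set $\Omega\subset G$ of finite horizontal perimeter $P(\Omega)$ obeys
\begin{equation}\label{eqiso}
\left(\int_0^\infty\Bigl(\frac{|\Omega\,\triangle\,\Omega g_t|}{t}\Bigr)^4
\frac{dt}{t}\right)^{1/4}\le C\,P(\Omega)\,.
\end{equation}
For $s=2$ this is the main inequality of \cite{NY2}, proved there by means of
foliated corona decompositions. Our proof is independent and works for every $s$.

The exponent has a simple heuristic explanation, which is already behind
\cite{NY2}. The automorphism which multiplies $X_1$ by $\e^{1/2}$ and $X_2$ by
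$\e^{-1/2}$ fixes $g_t$. Thus $g_t$ can be reached by travelling a distance of
order $t\e^{1/2}$ along $X_1$ and $t\e^{-1/2}$ along $X_2$. If
$|X_2u|\approx\e|X_1u|$ on the relevant scale, both parts of this path change $u$
by about $t\e^{1/2}|X_1u|$. On the other hand, turning the normal by an angle $\e$
increases the perimeter by a fraction $\e^2$. The sum over all scales of
$(\e^{1/2})^4$ should therefore be bounded.

\section{Outline of the proof}

Let $E$ be a finite-dimensional real normed space. For $H=(H_1,H_2)\in E^2$ we set
$\|H\|=\|H_1\|+\|H_2\|$. For $f\in C_c^\infty(G;E)$ we write
\begin{equation*}
Df=(X_1f,X_2f)\,,\qquad V_f(t)=\frac1t\int_G\|f(xg_t)-f(x)\|\,dx\,.
\end{equation*}
Integration along a horizontal curve gives $V_f(t)\le C\int_G\|Df\|\,dx$ for each
$t$. The core of the paper is the following improvement on average over the
scales.

\begin{theorem}\label{theo2}
There is $C$, depending only on $s$, such that the following holds for all
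$f\in C_c^\infty(G;E)$.
\begin{enumerate}
\item[(i)] If $E$ is a subspace of $L^1(\mu)$, then
\begin{equation*}
\left(\int_0^\infty V_f(t)^4\,\frac{dt}t\right)^{1/4}\le C\int_G\|Df\|\,dx\,.
\end{equation*}
\item[(ii)] If $E$ is a subspace of the dual of a unital $C^*$-algebra, and
$0<t_-<t_+$ are such that $N=\log(t_+/t_-)\ge2$, then
\begin{equation*}
\frac1N\int_{t_-}^{t_+}V_f(t)\,\frac{dt}t\le
C\,\frac{(\log N)^{1/4}}{N^{1/12}}\int_G\|Df\|\,dx\,.
\end{equation*}
\end{enumerate}
\end{theorem}

In Section~\ref{secelem} we construct nested partitions of unity, adapted to boxes
whose shape may depend on the previous steps. They play the role of the iterated
mollifications in \cite{CGM}. In Section~\ref{seckernel} we decompose the kernel
which represents $f(xg_t)-f(x)$ in terms of $Df$. The outcome is that $Df$ is
tested only against H\"older continuous functions, so that oscillations on much
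finer scales are harmless. In Section~\ref{secscalar} we let the boxes follow the
gradient and prove (i). Section~\ref{secflat} contains the algebraic description of
flat gradients in the noncommutative case, and Section~\ref{seccontrol} the proof
of (ii). In Section~\ref{secconcl} we pass from $G$ to $\Gamma$.

Some of the tools have well-known relatives. Invariance along a horizontal
direction was used to gain regularity along brackets by Ambrosio, Kleiner and
Le Donne \cite{AKL}. Localizing a measure by successive noisy observations is in
the spirit of Eldan's stochastic localization \cite{Eldan}, and our rule for
turning the boxes is a form of online gradient ascent \cite{Zinkevich}.
Lemma~\ref{lemdual} is the duality for optimal quantum measurements
\cite{Holevo,YKL}.

Up to Section~\ref{seccontrol}, constants denoted by $C$ depend only on $s$. In
particular they do not depend on $E$.

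\section{Elementary estimates on boxes and weights}\label{secelem}

For $H\in E^2$ and $v\in\R^2$ we set $H[v]=v_1H_1+v_2H_2$. If $A\in\R^{2\times2}$
has columns $v,v'$, we set $HA=(H[v],H[v'])$. By $\|A\|$ we denote the Euclidean
operator norm. We write $\nu(\theta)=(\cos\theta,\sin\theta)$ and
$\nu(\theta)^\perp=\nu(\theta+\pi/2)$.

We identify the span of $X_1,X_2$ with $\R^2$. Since the Lie algebra is free
nilpotent, each $A\in GL_2(\R)$ extends to an automorphism $\hat A$ of $G$, and
$\widehat{AB}=\hat A\hat B$. The dilations $\delta_r$ correspond to $A=r\Id$. The
Haar measure is bi-invariant, and balls of radius $r$ have measure proportional to
$r^Q$ for some $Q=Q(s)$. We define
\begin{equation*}
d_A(x,y)=|\hat A^{-1}(x^{-1}y)|\,,
\end{equation*}
and think of the unit balls of $d_A$ as boxes of shape $A$.

\begin{lemma}\label{lemauto}
Let $A,B\in GL_2(\R)$. Then:
\begin{enumerate}
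\item[(i)] If $\det A=t^2$ with $t>0$, then $\hat Ag_1=g_t$.
\item[(ii)] $d_A\le\|A^{-1}B\|\,d_B$.
\item[(iii)] $D(f\circ\hat A)=((Df)A)\circ\hat A$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion follows from $[AX_1,AX_2]=(\det A)[X_1,X_2]$, and the third is
the chain rule. An automorphism $\hat A$ maps horizontal curves to horizontal
curves and multiplies their length by at most $\|A\|$. Applying this to $A^{-1}B$
gives the second.
\end{proof}

For $A\in GL_2(\R)$ let
\begin{equation*}
\chi_A(x,y)=\frac{\exp(-d_A(x,y))}{\int_G\exp(-d_A(e,y'))\,dy'}\,.
\end{equation*}
A \emph{scheme} is a sequence of measurable functions
$A_k=A_k(z_0,\dots,z_{k-1})\in GL_2(\R)$, $k\ge0$, of points $z_j\in G$, where
$A_0$ is constant and
\begin{equation}\label{eqscheme}
\|A_k^{-1}A_{k+1}\|\le\frac12\qquad\text{everywhere, for all }k\,.
\end{equation}
Given a scheme and $f\in C_c^\infty(G;E)$, we define for $z=(z_0,\dots,z_k)$
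\begin{equation}\label{eqdefphi}
\phi_k(x;z)=\prod_{j=0}^k\chi_{A_j}(x,z_j)\,,\qquad
H_k(z)=\int_G\phi_k(x;z)\,Df(x)\,dx\,.
\end{equation}
Notice that $\phi_k$ and $H_k$ involve only $A_0,\dots,A_k$, so that $A_{k+1}$ may
be defined in terms of $H_k$.

\begin{lemma}\label{lemweights}
Every scheme has the following properties.
\begin{enumerate}
\item[(i)] $\int_G\phi_{k+1}\,dz_{k+1}=\phi_k$ and $\int_{G^{k+1}}\phi_k\,dz=1$.
In particular $\int_GH_{k+1}\,dz_{k+1}=H_k$.
\item[(ii)] For each $z$ the function $\log\phi_k(\cdot\,;z)$ is $2$-Lipschitz with
respect to $d_{A_k}$.
\item[(iii)] Fix $x\in G$. Let $\xi_0,\xi_1,\dots$ be independent random points of
$G$ with density $\chi_{\Id}(e,\cdot)$, and define recursively
$z_k=x\,\hat A_k(\xi_k)$. Then $(z_0,\dots,z_k)$ has density $\phi_k(x;\cdot)$, and
\begin{equation*}
d_{A_k}(x,z_l)\le2^{k-l}|\xi_l|\qquad\text{for all }l\ge k\,.
\end{equation*}
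\item[(iv)] Let $\Phi:E^2\to[0,\infty)$ be convex and positively one-homogeneous,
with $\Phi\le\|\cdot\|$. Then the numbers $I_k=\int_{G^{k+1}}\Phi(H_k)\,dz$ obey
\begin{equation*}
0\le I_0\le I_1\le\dots\le\int_G\|Df\|\,dx\,.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
The function $\chi_A(x,\cdot)$ is the probability density of $x\hat A(\xi_0)$. This
gives (i) and the first part of (iii). By (\ref{eqscheme}) and
Lemma~\ref{lemauto}(ii) we have $d_{A_j}\le2^{j-k}d_{A_k}$ for $j\le k$. Summation
over $j$ proves (ii). The same inequality and $d_{A_l}(x,z_l)=|\xi_l|$ prove the
rest of (iii). Finally, (iv) follows from (i) and Jensen's inequality.
\end{proof}

\section{Dyadic decomposition of the kernel}\label{seckernel}

We first represent the displacement by $g_1$ through a kernel which has some
regularity in $L^1$.

\begin{lemma}\label{lemkernel}
There is a compactly supported $K\in L^1(G;\R^2)$ such that
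\begin{equation}\label{eqrepr}
f(xg_1)-f(x)=\int_GDf(xy)[K(y)]\,dy
\end{equation}
for all $f\in C_c^\infty(G;E)$, and
\begin{equation}\label{eqmodulus}
\int_G|K(yh)-K(y)|\,dy\le C|h|^{1/2}\qquad\text{for all }h\in G\,.
\end{equation}
\end{lemma}
\begin{proof}
For $\kappa=(\kappa^1,\kappa^2)$ let $\Div\kappa=X_1\kappa^1+X_2\kappa^2$. We claim
that every $\psi\in C_c^\infty(G)$ with integral zero equals $-\Div\kappa$ for some
$\kappa\in C_c^\infty(G;\R^2)$.

In exponential coordinates the Haar measure is the Lebesgue measure, and $\psi$ is
the Euclidean divergence of a smooth field with compact support. We expand this
field in a basis $(Z_q)$ of left-invariant vector fields which are iterated
brackets of $X_1,X_2$. Each $Z_q$ is divergence-free, hence
$\psi=\sum_qZ_q\psi_q$ with $\psi_q\in C_c^\infty(G)$. As a differential operator,
$Z_q$ is a linear combination of products whose leftmost factor is $X_1$ or $X_2$.
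This proves the claim. Integration by parts then gives
\begin{equation}\label{eqparts}
\int_Gf(xy)\psi(y)\,dy=\int_GDf(xy)[\kappa(y)]\,dy\,.
\end{equation}

For a function $\rho$ on $G$ we write $\rho_i=2^{iQ}\rho\circ\delta_{2^i}$. Fix
$\rho\in C_c^\infty(G)$ with integral one, and choose $\kappa$ with
$\rho_1-\rho_0=-\Div\kappa$. By scaling, $\rho_{i+1}-\rho_i=-2^{-i}\Div\kappa_i$.
We sum (\ref{eqparts}) over $i\ge0$ and obtain
\begin{equation}\label{eqK0}
f(x)=\int_Gf(xy)\rho(y)\,dy+\int_GDf(xy)[K_0(y)]\,dy\,,\qquad
K_0=\sum_{i\ge0}2^{-i}\kappa_i\,.
\end{equation}
Integration along a shortest horizontal curve from $e$ to $h$ shows that
$\|\kappa_i(\cdot\,h)-\kappa_i\|_{L^1}\le C\min\{1,2^i|h|\}\le C2^{i/2}|h|^{1/2}$.
Therefore $K_0$ obeys (\ref{eqmodulus}), and so do its left translates.

Choose $\kappa'\in C_c^\infty(G;\R^2)$ with $\rho(g_1^{-1}\cdot)-\rho=-\Div\kappa'$.
Writing (\ref{eqK0}) at $xg_1$ and at $x$ and subtracting, we see that
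$K=\kappa'+K_0(g_1^{-1}\cdot)-K_0$ has the required properties.
\end{proof}

The next estimate holds for boxes of every shape, with the same constant. We equip
$(E^*)^2$ with the norm dual to that of $E^2$.

\begin{proposition}\label{proptest}
Let $f\in C_c^\infty(G;E)$, $t>0$, and $A\in GL_2(\R)$ with $\det A=t^2$. Let
$\phi:G\to(0,\infty)$ be such that $\log\phi$ is $2$-Lipschitz with respect to
$d_A$. Then there is $S:G\to(E^*)^2$ with
\begin{equation}\label{eqholder}
\|S(x)\|\le C\,,\qquad\|S(x)-S(y)\|\le C\,d_A(x,y)^{1/2}\qquad\text{for all }x,y\in G\,,
\end{equation}
such that
\begin{equation*}
\int_G\phi(x)\,\|f(xg_t)-f(x)\|\,dx=\int_G\phi(x)\,\langle S(x),Df(x)A\rangle\,dx\,.
\end{equation*}
\end{proposition}
\begin{proof}
We compose $f$ and $\phi$ with $\hat A$. Both integrals change by the same
Jacobian, so by Lemma~\ref{lemauto} we can assume $A=\Id$ and $t=1$.

Choose a measurable $\sigma:G\to E^*$ with $\|\sigma\|\le1$ and
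$\langle\sigma(x),f(xg_1)-f(x)\rangle=\|f(xg_1)-f(x)\|$. By (\ref{eqrepr}) and
Fubini's theorem the identity holds with $S=\tilde S/\phi$, where
\begin{equation*}
\tilde S_p(x)=\int_G\phi(xy^{-1})\,\sigma(xy^{-1})\,K_p(y)\,dy\,,\qquad p=1,2\,.
\end{equation*}
Since $K$ has compact support and $\phi(xy^{-1})\le\exp(2|y|)\phi(x)$, we have
$\|\tilde S\|\le C\phi$. For $|h|\le1$ a change of variables and
(\ref{eqmodulus}) give
\begin{equation*}
\|\tilde S(xh)-\tilde S(x)\|\le\int_G\phi(xy^{-1})\,|K(yh)-K(y)|\,dy
\le C\phi(x)|h|^{1/2}\,.
\end{equation*}
Together with $|\phi(xh)/\phi(x)-1|\le C|h|$ this proves (\ref{eqholder}) for
$d(x,y)\le1$. For larger distances the H\"older bound follows from $\|S\|\le C$.
\end{proof}

\section{Boxes which follow the gradient}\label{secscalar}

In this section the functions are scalar, and we regard $Du$ as a vector in
$\R^2$. At step $k$ we use a box of aspect ratio $\e_k$. Turning it by an angle
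$\e_k$ changes its metric only by a bounded factor. We shall see that this small
freedom is enough to keep the box aligned with the averaged gradient.

\begin{proposition}\label{proptrack}
Let $u\in C_c^\infty(G;\R)$, $\tau>0$, and $t_k=8^{-k}\tau$. Let $(\e_k)_{k\ge0}$ be
positive numbers with
\begin{equation}\label{eqeps}
\sum_{k\ge0}\e_k^2\le1\,,\qquad\frac12\le\frac{\e_{k+1}}{\e_k}\le2\,.
\end{equation}
Then
\begin{equation*}
\sum_{k\ge0}\e_k^{3/2}\,V_u(t_k)\le C\int_G|Du|\,dx\,.
\end{equation*}
\end{proposition}
\begin{proof}
We can assume $\int_G|Du|\,dx=1$.

{\bfseries Step 1. The scheme.}
Let $R_\theta$ be the rotation by the angle $\theta$ and
$P_k=\mathrm{diag}(\e_k^{1/2},\e_k^{-1/2})$. We start from $\theta_0=0$ and define
recursively, with $H_k$ as in (\ref{eqdefphi}) for $f=u$,
\begin{equation*}
A_k=t_kR_{\theta_k}P_k\,,\qquad\nu_k=\nu(\theta_k)\,,\qquad
\theta_{k+1}=\theta_k+\e_k\sgn(H_k\cdot\nu_k^\perp)\,,
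\end{equation*}
where $\sgn0=1$. The columns of $A_k$ are $t_k\e_k^{1/2}\nu_k$ and
$t_k\e_k^{-1/2}\nu_k^\perp$, and $\det A_k=t_k^2$. For $\alpha=\pm\e_k$ the matrix
\begin{equation*}
P_k^{-1}R_\alpha P_k=
\begin{pmatrix}\cos\alpha&-\e_k^{-1}\sin\alpha\\ \e_k\sin\alpha&\cos\alpha\end{pmatrix}
\end{equation*}
has norm at most $2$. Moreover $\|P_k^{-1}P_{k+1}\|\le\sqrt2$. Hence
$\|A_k^{-1}A_{k+1}\|\le2\sqrt2/8\le1/2$, and we have defined a scheme.

Let $\sfx$ be a random point of $G$ with density $|Du|$. Let $\xi_0,\xi_1,\dots$ be
as in Lemma~\ref{lemweights}(iii) and independent of $\sfx$, and set
$z_k=\sfx\,\hat A_k(\xi_k)$. Then $(\sfx,z_0,\dots,z_k)$ has density
$|Du(x)|\phi_k(x;z)$. We denote by $\calF_k$ the $\sigma$-algebra generated by
$z_0,\dots,z_k$, and by $w_k(z)=\int_G\phi_k|Du|\,dx$ the density of these
variables. Set
\begin{equation*}
W=\frac{Du(\sfx)}{|Du(\sfx)|}\,,\qquad M_k=\E[W\,|\,\calF_k]=\frac{H_k}{w_k}\,,
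\qquad\Delta_k=M_{k+1}-M_k\,.
\end{equation*}
We have $\E|\xi_l|\le C$. By Lemma~\ref{lemweights}(iii), $z_l\to\sfx$ almost
surely. Thus $W$ is measurable with respect to the $\sigma$-algebra generated by all
$z_l$, and $M_l\to W$ in $L^2$. Martingale increments are orthogonal, so that
\begin{equation}\label{eqtelescope}
\sum_{l\ge0}\E|\Delta_l|^2\le1\,.
\end{equation}

{\bfseries Step 2. The boxes stay aligned.}
Let $\lambda_k=\E|M_k\cdot\nu_k^\perp|$. Both $\nu_k$ and $\nu_{k+1}$ are
$\calF_k$-measurable, and
\begin{equation*}
\nu_{k+1}=(\cos\e_k)\,\nu_k+(\sin\e_k)\sgn(M_k\cdot\nu_k^\perp)\,\nu_k^\perp\,.
\end{equation*}
Since $|M_k|\le1$ and $\e_k\le1$, this gives
\begin{equation*}
\E[W\cdot\nu_{k+1}]-\E[W\cdot\nu_k]=\E[M_k\cdot(\nu_{k+1}-\nu_k)]
\ge\frac12\e_k\lambda_k-\frac12\e_k^2\,.
\end{equation*}
The left-hand side telescopes, and $|W\cdot\nu_k|\le1$. With (\ref{eqeps}) we obtain
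\begin{equation}\label{eqlag}
\sum_{k\ge0}\e_k\lambda_k\le5\,.
\end{equation}

{\bfseries Step 3. Estimate on one scale.}
Fix $k$ and $z=(z_0,\dots,z_k)$. By Lemma~\ref{lemweights}(ii) we can apply
Proposition~\ref{proptest} with $\phi=\phi_k(\cdot\,;z)$ and $A=A_k$. We obtain a
function $S:G\to\R^2$ which obeys (\ref{eqholder}) and
\begin{equation}\label{eqcond}
\int_G\phi_k\,|u(xg_{t_k})-u(x)|\,dx=w_k(z)\,\E_z[W\cdot A_kS(\sfx)]\,.
\end{equation}
Here $\E_z$ is the expectation conditioned on the given values of
$z_0,\dots,z_k$. Under this conditioning $S$ and $A_k$ are deterministic.

We insert $W=M_k+\sum_{l\ge k}\Delta_l$, which is legitimate for almost every $z$.
The form of the columns of $A_k$ shows that
\begin{equation*}
|M_k\cdot A_kS(\sfx)|\le Ct_k\bigl(\e_k^{1/2}+\e_k^{-1/2}|M_k\cdot\nu_k^\perp|\bigr)\,.
\end{equation*}
For $l\ge k$ the vector $S(z_l)$ is $\calF_l$-measurable, hence
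$\E_z[\Delta_l\cdot A_kS(z_l)]=0$. Using (\ref{eqholder}),
Lemma~\ref{lemweights}(iii) and $\|A_k\|=t_k\e_k^{-1/2}$, we get
\begin{align*}
\E_z[\Delta_l\cdot A_kS(\sfx)]
&=\E_z\bigl[\Delta_l\cdot A_k(S(\sfx)-S(z_l))\bigr]\\
&\le Ct_k\e_k^{-1/2}\,2^{(k-l)/2}\,\E_z\bigl[|\xi_l|^{1/2}|\Delta_l|\bigr]\,.
\end{align*}
These bounds no longer contain $S$. We insert them in (\ref{eqcond}) and integrate
in $z$. By Lemma~\ref{lemweights}(i) the left-hand side becomes $t_kV_u(t_k)$. The
Cauchy--Schwarz inequality and $\E|\xi_l|\le C$ then yield
\begin{equation}\label{eqonescale}
V_u(t_k)\le C\e_k^{1/2}+C\e_k^{-1/2}(\lambda_k+b_k)\,,\qquad
b_k=\sum_{j\ge0}2^{-j/2}\bigl(\E|\Delta_{k+j}|^2\bigr)^{1/2}\,.
\end{equation}

{\bfseries Step 4. Summation.}
By (\ref{eqtelescope}) and Young's inequality, $\sum_kb_k^2\le C$. We multiply
(\ref{eqonescale}) by $\e_k^{3/2}$ and sum. Recalling (\ref{eqeps}) and
(\ref{eqlag}),
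\begin{equation*}
\sum_k\e_k^{3/2}V_u(t_k)\le C\sum_k\bigl(\e_k^2+\e_k\lambda_k+\e_kb_k\bigr)\le C\,.
\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}(i)]
We start with a scalar function $u$. Fix $\tau>0$ and an integer $J\ge0$. Let
$v_k=V_u(8^{-k}\tau)$ and $\beta=(\sum_{k=0}^Jv_k^4)^{1/4}$, and assume $\beta>0$.
The numbers
\begin{equation*}
\e_k=\frac1{2\beta^2}\max_{0\le j\le J}2^{-|k-j|}v_j^2
\end{equation*}
obey (\ref{eqeps}), because $\sum_{i\in\Z}4^{-|i|}=5/3$. For $k\le J$ we have
$\e_k\ge v_k^2/(2\beta^2)$. Therefore Proposition~\ref{proptrack} gives
\begin{equation*}
2^{-3/2}\beta\le\sum_k\e_k^{3/2}v_k\le C\int_G|Du|\,dx\,.
\end{equation*}
Since $\tau$ and $J$ are arbitrary, we conclude that
$\sum_{k\in\Z}V_u(8^k\tau)^4\le C(\int_G|Du|\,dx)^4$ for every $\tau$. Integration
over $\tau\in(1,8)$ with respect to $d\tau/\tau$ proves the assertion for $u$.

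Now let $E\subset L^1(\mu)$. By treating real and imaginary parts separately we can
assume that the functions in $E$ are real. We fix representatives for a basis of
$E$, and set $u_\omega(x)=f(x)(\omega)$. Then $u_\omega\in C_c^\infty(G;\R)$ and
\begin{equation*}
V_f(t)=\int V_{u_\omega}(t)\,d\mu(\omega)\,,\qquad
\iint|Du_\omega|\,dx\,d\mu(\omega)\le\int_G\|Df\|\,dx\,.
\end{equation*}
The assertion follows from the scalar case and Minkowski's inequality.
\end{proof}

\section{Flat gradients in the dual of a $C^*$-algebra}\label{secflat}

Let $\frA$ be a $C^*$-algebra with unit $\one$, and let $\frA_h^*$ be the real space
of bounded hermitian functionals, with its usual order. A positive functional
$\psi$ has norm $\psi(\one)$. Consequently,
\begin{equation}\label{eqorder}
-\psi\le\varphi\le\psi\qquad\text{implies}\qquad\|\varphi\|\le\psi(\one)\,,
\end{equation}
as one sees from $2\varphi=(\psi+\varphi)-(\psi-\varphi)$.

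Fix a positive multiple $m$ of $4$. In this section and the next,
$\nu_j=\nu(2\pi j/m)$, $j\in\Z/m\Z$, are the vertices of a regular polygon. A
\emph{resolution} is a family $a=(a_j)_{j\in\Z/m\Z}$ of positive elements of $\frA$
with $\sum_ja_j=\one$. For $H\in(\frA_h^*)^2$ we define
\begin{equation}\label{eqdefPhi}
\ell_a(H)=\sum_jH[\nu_j](a_j)\,,\qquad\Phi(H)=\sup_a\ell_a(H)\,.
\end{equation}
If $H$ is a pair of integrable functions, then $\Phi(H)$ is the integral of a
polygonal norm of $H$, and an optimal resolution sorts the points according to the
direction of $H$.

The function $\Phi$ is convex and positively one-homogeneous. The choice
$a_j=\one/m$ shows $\Phi\ge0$. Moreover $\Phi(H)\le\|H\|$, since
$-\one\le\sum_jc_ja_j\le\one$ whenever $c_j\in[-1,1]$.

\begin{lemma}\label{lemdual}
For each $H\in(\frA_h^*)^2$ there is $\psi\in\frA_h^*$ such that
$\psi(\one)=\Phi(H)$ and $\psi\ge H[\nu_j]$ for all $j$.
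\end{lemma}
\begin{proof}
For positive $b\in\frA$ let $q(b)$ be the supremum of $\sum_jH[\nu_j](b_j)$ over all
positive $b_j$ with $\sum_jb_j=b$. The function $q$ is concave and positively
one-homogeneous, and $|q(b)|\le\|H\|\|b\|$. The unit is an interior point of the
positive cone in the self-adjoint part of $\frA$. By the Hahn--Banach theorem there
is $\psi\in\frA_h^*$ with
\begin{equation*}
q(b)\le q(\one)+\psi(b-\one)\qquad\text{for all }b\ge0\,.
\end{equation*}
The choices $b=0$ and $b=2\cdot\one$ give $\psi(\one)=q(\one)=\Phi(H)$. Hence
$\psi(b)\ge q(b)\ge H[\nu_j](b)$ for all $b\ge0$ and all $j$.
\end{proof}

Given a resolution $a$, we define linear contractions $T_{jl}:\frA^*\to\frA^*$ by
\begin{equation*}
(T_{jl}\varphi)(b)=\varphi(a_jba_l)\,.
\end{equation*}
Their sum over all $j,l$ is the identity, and $T_{jj}$ preserves the order. For
$\varphi\ge0$ the Cauchy--Schwarz inequality and $a_j^2\le a_j$ imply
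\begin{equation}\label{eqCS}
\|T_{jl}\varphi\|\le\varphi(a_j)^{1/2}\varphi(a_l)^{1/2}\,.
\end{equation}
We let $T_{jl}$ act on pairs componentwise.

Suppose that $a$ is almost optimal for $H$. We shall show that $T_{jl}H$ almost
vanishes in the direction $\nu_j-\nu_l$ if $j\ne l$, and that $T_{jj}H$ is of
relative size $1/m$ in the direction $\nu_j^\perp$. The diagonal pieces can be
summed without loss. Summing the other pieces costs a power of $m$, but their
accuracy is not limited by the mesh of the polygon. This is the reason for using a
polygon and not a circle.

\begin{proposition}\label{propflat}
There are matrices $A_{jl}\in SL_2(\R)$, depending only on $m$, $j$ and $l$, with
$\|A_{jl}\|=\|A_{jl}^{-1}\|\le m^{3/2}$, such that for every resolution $a$ and every
$H\in(\frA_h^*)^2$
\begin{equation*}
\sum_{j,l}\|T_{jl}HA_{jl}\|\le Cm^{-1/2}\Phi(H)
+Cm^{11/2}(\log m)^2\bigl(\Phi(H)-\ell_a(H)\bigr)\,.
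\end{equation*}
\end{proposition}
\begin{proof}
We set
\begin{equation*}
n_{jj}=\nu_j^\perp\,,\quad\eta_{jj}=m^{-1}\,,\qquad\text{and}\qquad
n_{jl}=\frac{\nu_j-\nu_l}{|\nu_j-\nu_l|}\,,\quad\eta_{jl}=m^{-3}\quad\text{for }j\ne l\,.
\end{equation*}
Let $A_{jl}$ be the matrix with columns $-\eta_{jl}^{1/2}n_{jl}^\perp$ and
$\eta_{jl}^{-1/2}n_{jl}$. It has determinant one and the stated norms, and
\begin{equation}\label{eqsplit}
\|T_{jl}HA_{jl}\|\le\eta_{jl}^{1/2}\|T_{jl}H\|+\eta_{jl}^{-1/2}\|T_{jl}H[n_{jl}]\|\,.
\end{equation}

Let $\psi$ be as in Lemma~\ref{lemdual}, and $\psi_j=\psi-H[\nu_j]\ge0$. Since
$\psi_j+\psi_{j+m/2}=2\psi$, we have $0\le\psi_j\le2\psi$. Define the nonnegative
numbers $y_j=\psi(a_j)$ and $r_j=\psi_j(a_j)$. With the abbreviations $y=\Phi(H)$
and $r=\Phi(H)-\ell_a(H)$ we have
\begin{equation*}
\sum_jy_j=y\,,\qquad\sum_jr_j=r\,.
\end{equation*}
The components of $H$ are $\psi-\psi_0$ and $\psi-\psi_{m/4}$. Hence (\ref{eqCS})
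gives $\|T_{jl}H\|\le6(y_jy_l)^{1/2}$, and
\begin{equation}\label{eqexpensive}
\sum_j\|T_{jj}H\|\le6y\,,\qquad\sum_{j\ne l}\|T_{jl}H\|\le6my\,.
\end{equation}

We turn to the second term in (\ref{eqsplit}), starting with $j=l$. Let
$\alpha=2\pi/m$. From $H[\nu_{j\pm1}]\le\psi$ and
$\nu_{j\pm1}=(\cos\alpha)\nu_j\pm(\sin\alpha)\nu_j^\perp$ we obtain
\begin{equation*}
\pm(\sin\alpha)\,H[\nu_j^\perp]\le(1-\cos\alpha)\,\psi+(\cos\alpha)\,\psi_j\,.
\end{equation*}
We apply $T_{jj}$ and use (\ref{eqorder}) and $a_j^2\le a_j$. This yields
\begin{equation}\label{eqdiag}
\sum_j\|T_{jj}H[n_{jj}]\|\le\sum_j\frac{(1-\cos\alpha)y_j+r_j}{\sin\alpha}
\le C\Bigl(\frac ym+mr\Bigr)\,.
\end{equation}

For $j\ne l$ we have $H[\nu_j-\nu_l]=\psi_l-\psi_j$. By (\ref{eqCS}) and
$\psi_j,\psi_l\le2\psi$,
\begin{equation*}
\|T_{jl}H[n_{jl}]\|\le\frac{(2y_jr_l)^{1/2}+(2r_jy_l)^{1/2}}{|\nu_j-\nu_l|}\,.
\end{equation*}
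For each $j$ one has $\sum_{l\ne j}|\nu_j-\nu_l|^{-1}\le Cm\log m$. The
Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eqoff}
\sum_{j\ne l}\|T_{jl}H[n_{jl}]\|\le Cm(\log m)\,(yr)^{1/2}\,.
\end{equation}

Inserting (\ref{eqexpensive}), (\ref{eqdiag}) and (\ref{eqoff}) in (\ref{eqsplit}), we
arrive at
\begin{equation*}
\sum_{j,l}\|T_{jl}HA_{jl}\|\le
C\Bigl(m^{-1/2}y+m^{3/2}r+m^{5/2}(\log m)(yr)^{1/2}\Bigr)\,.
\end{equation*}
The last term in the parentheses is at most $m^{-1/2}y+m^{11/2}(\log m)^2r$, which
concludes the proof.
\end{proof}

\section{Control of the oscillation with the defect}\label{seccontrol}

Different pieces $T_{jl}f$ require differently oriented boxes, so a single box can
no longer follow the gradient. We use round weights on widely separated scales
instead. Given $\tau>0$ we set
\begin{equation}\label{eqround}
t_k=m^{-11k}\tau\,,\qquad A_k=m^{3/2}t_k\Id\,.
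\end{equation}
This is a scheme. The next estimate bounds the oscillation on the scale $t_k$ by
the amount of $\Phi$ which is lost when one passes from the averages $H_{k+1}$ to the
coarser averages $H_k$.

\begin{proposition}\label{propdefect}
Let $E\subset\frA_h^*$ and $f\in C_c^\infty(G;E)$. Let $I_k$ be defined as in
Lemma~\ref{lemweights}(iv), with the scheme (\ref{eqround}) and $\Phi$ from
(\ref{eqdefPhi}). Then for all $k\ge0$
\begin{equation*}
V_f(t_k)\le Cm^{-1/2}\int_G\|Df\|\,dx+Cm^{11/2}(\log m)^2\,(I_{k+1}-I_k)\,.
\end{equation*}
\end{proposition}
\begin{proof}
Fix $k$, $z=(z_0,\dots,z_k)$, and a resolution $a$. For a pair $(j,l)$ let
$B=t_kA_{jl}$. Then $\det B=t_k^2$, and
\begin{equation*}
\|B\|\le m^{3/2}t_k\,,\qquad\|A_k^{-1}B\|\le1\,,\qquad\|B^{-1}A_{k+1}\|\le m^{-8}\,.
\end{equation*}
By Lemma~\ref{lemauto}(ii) and Lemma~\ref{lemweights}(ii), $\log\phi_k$ is
$2$-Lipschitz with respect to $d_B$. We apply Proposition~\ref{proptest} to
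$T_{jl}f$, with values in the real normed space $T_{jl}E$, and obtain
\begin{equation*}
\int_G\phi_k\,\|T_{jl}f(xg_{t_k})-T_{jl}f(x)\|\,dx
=\iint\phi_{k+1}\,\langle S(x),T_{jl}Df(x)B\rangle\,dx\,dz_{k+1}\,.
\end{equation*}
On the right we write $S(x)=S(z_{k+1})+(S(x)-S(z_{k+1}))$. The first summand
contributes at most
\begin{equation*}
Ct_k\int_G\|T_{jl}H_{k+1}A_{jl}\|\,dz_{k+1}\,.
\end{equation*}
The second summand has norm at most $Cm^{-4}d_{A_{k+1}}(x,z_{k+1})^{1/2}$, and
\begin{equation*}
\int_G\phi_{k+1}\,d_{A_{k+1}}(x,z_{k+1})^{1/2}\,dz_{k+1}\le C\phi_k\,.
\end{equation*}
Hence it contributes at most $Cm^{-5/2}t_k\int_G\phi_k\|Df\|\,dx$.

We sum over the $m^2$ pairs, and use $f=\sum_{j,l}T_{jl}f$ and
Proposition~\ref{propflat}. Since $\ell_a$ is linear,
$\int\ell_a(H_{k+1})\,dz_{k+1}=\ell_a(H_k)$. Moreover
$\int\Phi(H_{k+1})\,dz_{k+1}\le\int\phi_k\|Df\|\,dx$. We conclude that
\begin{align*}
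\frac1{t_k}\int_G\phi_k\,\|f(xg_{t_k})-f(x)\|\,dx
\le{}&Cm^{-1/2}\int_G\phi_k\|Df\|\,dx\\
&+Cm^{11/2}(\log m)^2\left(\int_G\Phi(H_{k+1})\,dz_{k+1}-\ell_a(H_k)\right).
\end{align*}
The resolution appears only in the last term. Optimizing in $a$, we can replace
$\ell_a(H_k)$ by $\Phi(H_k)$. Integration in $z$ gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}(ii)]
The maps which send a functional to its real and imaginary parts are real-linear
contractions from $\frA^*$ to $\frA_h^*$. We can therefore assume
$E\subset\frA_h^*$, and we normalize $\int_G\|Df\|\,dx=1$. By
Lemma~\ref{lemweights}(iv) the defects in Proposition~\ref{propdefect} add up to at
most one. Thus for all $\tau>0$ and all integers $J\ge1$
\begin{equation*}
\sum_{k=0}^{J-1}V_f(m^{-11k}\tau)\le CJm^{-1/2}+Cm^{11/2}(\log m)^2\,.
\end{equation*}
We take $J=\lceil N/(11\log m)\rceil$ and integrate over $\tau\in(m^{-11}t_+,t_+)$
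with respect to $d\tau/\tau$. The result is
\begin{equation*}
\frac1N\int_{t_-}^{t_+}V_f(t)\,\frac{dt}t\le
Cm^{-1/2}+C\,\frac{m^{11/2}(\log m)^3}N\,.
\end{equation*}
It remains to choose for $m$ the smallest multiple of $4$ which is larger than
$N^{1/6}(\log N)^{-1/2}$.
\end{proof}

\section{Discretization and conclusion of the proof}\label{secconcl}

We now transfer an embedding of a ball in $\Gamma$ to the free group $G$. Only a
homomorphism defined on $G$ is needed, and it does not have to be injective or
surjective. In this section constants may depend on $\Gamma$ and $d_\Gamma$.

\begin{proposition}\label{propdiscrete}
Let $\Gamma$ be as in Theorem~\ref{theo1}. For every sufficiently large step $s$
there are $c,C,R_0>0$ with the following property. Let $R\ge R_0$, let $\calX$ be a
Banach space, and let $h:B_R^\Gamma\to\calX$ obey (\ref{eqdist}) with $D\le\log R$.
Then there are a finite-dimensional real subspace $E\subset\calX$ and
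$f\in C_c^\infty(G;E)$ such that
\begin{equation*}
\int_G\|Df\|\,dx\le CR^Q\qquad\text{and}\qquad
V_f(t)\ge\frac cD\,R^Q\quad\text{for all }t\in[R^{1/2},cR]\,.
\end{equation*}
\end{proposition}
\begin{proof}
By Gromov's theorem \cite{Gromov}, $\Gamma$ has a nilpotent subgroup $\Gamma'$ of
finite index, which can be taken torsion-free. It is not abelian. By Malcev's
theorem \cite[Chapter~II]{Rag}, $\Gamma'$ is a cocompact lattice in a simply
connected nilpotent Lie group $L$, which is not abelian either. We fix a
left-invariant Riemannian distance $d_L$ on $L$. By the \v{S}varc--Milnor lemma
$d_L$ and $d_\Gamma$ are bi-Lipschitz equivalent on $\Gamma'$. Let $s$ be at least
the step of $L$.

The Lie algebra $\mathfrak l$ of $L$ is nilpotent and not abelian, hence
$[\mathfrak l,\mathfrak l]\ne[\mathfrak l,[\mathfrak l,\mathfrak l]]$. Choose
$U_1,U_2\in\mathfrak l$ with
$[U_1,U_2]\notin[\mathfrak l,[\mathfrak l,\mathfrak l]]$, and let $\pi:G\to L$ be the
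homomorphism whose differential maps $X_p$ to $U_p$. It is Lipschitz from $d$ to
$d_L$, and $\pi(g_t)=\exp(t^2[U_1,U_2])$.

Consider a curve of length $\ell$ in $L$ which starts at the identity, and project
it to the quotient with Lie algebra
$\mathfrak l/[\mathfrak l,[\mathfrak l,\mathfrak l]]$. This quotient has step two, so
the exponential coordinates of the endpoint are bounded by $C(\ell+\ell^2)$. It
follows that
\begin{equation}\label{eqfar}
d_L(e,\pi(g_t))\ge ct\qquad\text{for all }t\ge1\,.
\end{equation}

We can assume $h(e)=0$. Let $E$ be the real span of the values of $h$. Choose a
nonnegative $\vartheta\in C_c^\infty(L)$ with
$\sum_{\gamma\in\Gamma'}\vartheta(\gamma^{-1}y)=1$ for all $y\in L$, and set
\begin{equation*}
\tilde h(y)=\sum_{\gamma\in\Gamma'}\vartheta(\gamma^{-1}y)\,h(\gamma)
\qquad\text{for }d_L(e,y)<c_0R\,.
\end{equation*}
If $c_0$ is small and $R$ is large, only points of $B_R^\Gamma$ occur in the sum.
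For each $y$ the number of nonzero terms is bounded, and the corresponding values
$h(\gamma)$ differ from each other by at most $C$. Therefore
\begin{equation}\label{eqinterp}
\|\nabla\tilde h\|\le C\,,\qquad\|\tilde h\|\le CR\,,\qquad
\|\tilde h(y)-\tilde h(y')\|\ge\frac cD\,d_L(y,y')-C\,.
\end{equation}

Choose $c_1>0$ so that $\pi$ maps $\{|x|\le2c_1R\}$ into the domain of $\tilde h$. By
dilating a fixed cutoff function we find $\zeta\in C_c^\infty(\{|x|<2c_1R\})$ with
$0\le\zeta\le1$, $|D\zeta|\le C/R$, and $\zeta=1$ on $\{|x|\le c_1R\}$. Let
$f=\zeta\cdot(\tilde h\circ\pi)$. Then $\|Df\|\le C$, which proves the first
estimate.

Assume $|x|\le c_1R/2$ and $R^{1/2}\le t\le c_1R/(2|g_1|)$. Then $\zeta=1$ at both
$x$ and $xg_t$. By (\ref{eqfar}) and (\ref{eqinterp}),
\begin{equation*}
\|f(xg_t)-f(x)\|\ge\frac{ct}D-C\ge\frac{ct}{2D}\,,
\end{equation*}
where the last step holds for large $R$ because $t/D\ge R^{1/2}/\log R$.
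Integration over these $x$ proves the second estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
The distortion is at least one, so it suffices to consider large $R$. Let $h$ obey
(\ref{eqdist}). If $D>\log R$, both bounds hold for $D$. Otherwise let $f$ be as in
Proposition~\ref{propdiscrete}, and set $t_-=R^{1/2}$ and $t_+=cR$. Then
$N=\log(t_+/t_-)$ is comparable to $\log R$.

In case (i), Theorem~\ref{theo2}(i) gives $cD^{-1}N^{1/4}\le C$. In case (ii),
Theorem~\ref{theo2}(ii) gives $cD^{-1}\le CN^{-1/12}(\log N)^{1/4}$. These are the
asserted bounds.
\end{proof}

\section{Upper bound}\label{secupper}

The sharpness of our estimates can be read off from known constructions. Naor and
Young \cite{NY2} proved that the three-dimensional discrete Heisenberg group
$\mathbb H_\Z$ obeys
\begin{equation}\label{eqNY}
c_{\ell^1}(\mathbb H_\Z,R)\le C(\log R)^{1/4}\,.
\end{equation}
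Hence $1/4$ is the largest exponent for which Theorem~\ref{theo1}(i) holds for all
$\Gamma$. Likewise, for no $s\ge2$ can the exponent $4$ in Theorem~\ref{theo2}(i) be
replaced by some $q<4$. Indeed, Proposition~\ref{propdiscrete} applies to
$\mathbb H_\Z$ with every $s\ge2$, and would then give the lower bound
$c(\log R)^{1/q}$, contradicting (\ref{eqNY}).

Individual groups can have a larger exponent, as the value $1/2$ for the
five-dimensional Heisenberg group shows \cite{NY1}. We do not determine the exponent
of each group. It is never larger than $1/2$, because Assouad's construction
\cite{Assouad} embeds $B_R^\Gamma$ into a Hilbert space, and thus into $L^1$, with
distortion at most $C(\log R)^{1/2}$ (see \cite{Ryoo}).

Since $\ell^1$ is a subspace of $S_1$, the bound (\ref{eqNY}) and
Theorem~\ref{theo1}(ii) give
\begin{equation*}
c\,\frac{(\log R)^{1/12}}{(\log\log R)^{1/4}}\le c_{S_1}(\mathbb H_\Z,R)\le
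C(\log R)^{1/4}\,.
\end{equation*}
The exact exponent remains open. The qualitative question, however, has a complete
answer. A virtually abelian group is quasi-isometric to some $\Z^n$, and therefore
embeds bi-Lipschitzly into $\ell^1$. Thus a finitely generated group of polynomial
growth admits a bi-Lipschitz embedding into some noncommutative $L^1$ space if and
only if it is virtually abelian.

\end{document}
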